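\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dirac}{\boldsymbol{\delta}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Pack}{Pack}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Covering and packing of the sphere]{Covering and packing of the sphere by spherical caps: the exact order of the second term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of the second term in the best-covering and best-packing (Tammes) problems on the unit sphere $\mathbb{S}^2$. The least covering radius of $N$ points exceeds $(8\pi/3\sqrt3)^{1/2}N^{-1/2}$ by a quantity of exact order $N^{-1}$. The greatest separation distance falls short of $(8\pi/\sqrt3)^{1/2}N^{-1/2}$ by a quantity of exact order $N^{-5/6}$. Both problems are governed to first order by the triangular lattice, but curvature affects them at different rates. As a consequence, the error term in the best Hausdorff approximation of the ball by inscribed polytopes with $N$ vertices has exact order $N^{-3/2}$.

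The coverings are built from a dyadic hierarchy of low-angle grain boundaries. The bound for packings comes from attaching to a packing an approximate solution of the Helmholtz equation and estimating a trilinear oscillatory integral.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two classical ways of placing $N$ equal caps on the unit sphere $\sph\subset\R^3$: so that they cover the sphere, or so that they do not overlap. In the plane the triangular lattice solves both problems. The sphere carries no such lattice, and we determine the order of the resulting loss. Distances are geodesic unless stated otherwise, and $a_N\asymp b_N$ means that $cb_N\le a_N\le Cb_N$ for all large $N$, with positive constants $c$ and $C$.

\subsection*{Covering for the sphere}
The \emph{covering radius} of an $N$-point set $X_N\subset\sph$, and its least value, are
\[
\rho(X_N):=\max_{x\in\sph}\min_{y\in X_N}\dist(x,y),\qquad \rho_N:=\min_{X_N}\rho(X_N).
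\]
Brauchart, Dick, Saff, Sloan, Wang and Womersley \cite{BDSSWW} bounded $\rho(X_N)$ by a power of the worst-case cubature error. They deduced that QMC-design sequences for $\mathbb{W}_1^s(\sph)$ attain the optimal order $N^{-1/2}$, extending a theorem of Yudin \cite{Yu} on spherical designs. The benchmark for all such results is $\rho_N$ itself. Its leading term is classical (see Fejes T\'oth \cite{FT}):
\[
\rho_N\sim\Big(\frac{8\pi}{3\sqrt3}\Big)^{1/2}N^{-1/2}.
\]
B\"or\"oczky \cite{Bo} studied the remainder in the language of polytopal approximation. In terms of $\rho_N$, he showed that it is $O(N^{-3/4})$ and at least $f(N)N^{-3/2}$ for some $f(N)\to\infty$. The lower bound ruled out an asymptotic expansion of the kind conjectured by Gruber. Patching together pieces of lattice improves the upper bound to $O(N^{-5/6})$.

\subsection*{Packing for the sphere}
The \emph{separation distance} of $X_N$, and its greatest value, are
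\[
\delta(X_N):=\min_{x\ne y\in X_N}\dist(x,y),\qquad \delta_N:=\max_{X_N}\delta(X_N).
\]
Finding $\delta_N$ is the Tammes problem. The standard asymptotic estimate, due to Fejes T\'oth \cite{FT} and to Habicht and van der Waerden \cite{HW}, is
\[
0\le\Big(\frac{8\pi}{\sqrt3}\Big)^{1/2}N^{-1/2}-\delta_N\le CN^{-2/3}
\]
for large $N$; see the survey \cite{SK}. Steinerberger \cite{St} recently adapted the construction of \cite{HW} to Riesz energies. To our knowledge, the order of the remainder has not been determined in either problem.

\subsection*{The results}
Our two main theorems settle this question.

\begin{theorem}\label{thm:cov}
As $N\to\infty$,
\[
\rho_N-\Big(\frac{8\pi}{3\sqrt3}\Big)^{1/2}N^{-1/2}\asymp N^{-1}.
\]
\end{theorem}

\begin{theorem}\label{thm:pack}
As $N\to\infty$,
\[
\Big(\frac{8\pi}{\sqrt3}\Big)^{1/2}N^{-1/2}-\delta_N\asymp N^{-5/6}.
\]
\end{theorem}

Thus the density of a best covering differs from its planar value by order $N^{-1/2}$, and that of a best packing by order $N^{-1/3}$. We do not prove that the normalized remainders converge.

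The Hausdorff distance from the convex hull of $X_N$ to the unit ball is $1-\cos\rho(X_N)$, as one sees from the support functions. Theorem~\ref{thm:cov} therefore closes the gap left in \cite{Bo} for the ball.

\begin{corollary}
The least Hausdorff distance from the unit ball of $\R^3$ to a polytope with $N$ vertices on $\sph$ exceeds $4\pi/(3\sqrt3\,N)$ by a quantity $\asymp N^{-3/2}$.
\end{corollary}

Optimal configurations are known to be asymptotically hexagonal \cite{Gr}. We obtain the following rates.

\begin{corollary}\label{cor:hex}
All but $O(N^{1/2})$ Voronoi cells of a best covering, and all but $O(N^{2/3})$ Voronoi cells of a best packing, are hexagons.
\end{corollary}

The exponents differ for a simple reason. A small shear of the lattice costs a covering an amount quadratic in the shear, and costs a packing an amount linear in it. A covering can therefore absorb curvature through widely spaced dislocations, whereas a packing can do no better, in order of magnitude, than independent patches of lattice. The proofs do not rely on this heuristic.

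Several ideas come from earlier work. Counting the areas of triangles goes back to Fejes T\'oth \cite{FT}, and B\"or\"oczky \cite{Bo} brought complex analysis to the covering problem through quasiconformal maps. Low-angle grain boundaries are due to Read and Shockley \cite{RS} (see \cite{LL} for a rigorous treatment), and their role on the sphere was described in \cite{BNT}. Our hierarchy resembles the dyadic networks of branched transport \cite{Xi}. The sixth power in Section~\ref{sec:covlower} is the orientational order parameter of \cite{NH}, and the triple product in Section~\ref{sec:packupper} is the cubic density-wave invariant of \cite{AM}. Lemma~\ref{lem:osc} is a special case of the estimates of Christ, Li, Tao and Thiele \cite{CLTT}.

Section~\ref{sec:setting} restates the theorems on a sphere of large radius. Theorem~\ref{thm:cov} is proved in Section~\ref{sec:cov} and Theorem~\ref{thm:pack} in Section~\ref{sec:pack}. The proofs of three auxiliary lemmas are deferred to Section~\ref{sec:aux}.

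\section{The rescaled setting}\label{sec:setting}

Let $S_R$ be the sphere of radius $R$. Throughout, $R$ is sufficiently large, $c$ and $C$ denote positive absolute constants, and $|\cdot|$ denotes the area of a region. We identify $\R^2$ with $\mathbb{C}$. The lattice $\Lambda:=\Z+e^{i\pi/3}\Z$ has separation $1$, covering radius $r_0:=1/\sqrt3$ and cell area $\sqrt3/2$. Put
\[
n(R):=\frac{2}{\sqrt3}\,|S_R|=\frac{8\pi R^2}{\sqrt3}.
\]
Let $\Cov(R)$ be the least size of a subset of $S_R$ with covering radius at most $r_0$, and let $\Pack(R)$ be the greatest size of a subset with separation at least $1$.

\begin{proposition}\label{prop:main}
As $R\to\infty$,
\[
\Cov(R)-n(R)\asymp R,\qquad n(R)-\Pack(R)\asymp R^{4/3}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:cov} and \ref{thm:pack}]
Define $R_N$ by $n(R_N)=N$. We have $\rho_N\le r_0/R$ exactly when $\Cov(R)\le N$, and $\delta_N\ge1/R$ exactly when $\Pack(R)\ge N$. Proposition~\ref{prop:main} thus gives $R_N-r_0/\rho_N\asymp1$ and $1/\delta_N-R_N\asymp R_N^{1/3}$. Taking reciprocals yields the theorems.
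\end{proof}

\subsection{Delaunay triangles}
Let $X\subset S_R$ have $N$ points and covering radius at most $1$. Triangulating the facets of its convex hull gives $2N-4$ flat \emph{Delaunay triangles}. The open cap cut off by the plane of such a triangle contains no point of $X$. Hence its circumradius is at most the covering radius of $X$. For a triangle $T$ with Euclidean side lengths $l_1,l_2,l_3$, put
\[
\eps_T:=\max_i|l_i-1|\le1 .
\]
The next lemma, proved in Section~\ref{sec:aux}, expresses the difference between the two problems.

\begin{lemma}\label{lem:stab}
\textup{(a)} If $X$ has covering radius at most $r_0$, then
\[
c\sum_T\eps_T^2\le N-n(R)+C.
\]
\textup{(b)} If $X$ is a maximal $1$-separated set, then
\[
c\sum_T\eps_T\le n(R)-N+C.
\]
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:hex}]
Fix a small $\kappa>0$. If every triangle at a vertex has $\eps_T\le\kappa$, there are six of them, and the Voronoi cell is a hexagon. Rescale a best covering to $R=r_0/\rho_N$. Then $N-n(R)=O(R)$, so only $O(R)$ triangles have $\eps_T>\kappa$. Rescale a best packing to $R=1/\delta_N$ and extend it to a maximal $1$-separated set. This adds $O(R^{4/3})$ points, each with $O(1)$ neighbors, and only $O(R^{4/3})$ triangles have $\eps_T>\kappa$. Cells of original points with no added neighbor are unchanged.
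\end{proof}

\subsection{Stereographic coordinates}\label{sec:stereo}
Given $p\in S_R$, project from $-p$ onto the tangent plane at $p$. The metric becomes $\lambda(z)|dz|$, where
\[
\lambda(z):=\big(1+|z|^2/4R^2\big)^{-1},
\]
and the chordal distance becomes $\sqrt{\lambda(z)\lambda(z')}\,|z-z'|$. Empty caps go to empty discs. So the straight triangles on the projected vertices form a planar Delaunay triangulation of a region containing $\{|z|\le2R\}$. We denote these triangles by $T$ as well, keeping the numbers $\eps_T$. If $z\in T$ and $|z|\le2R$, each side $e$ of $T$ satisfies
\begin{equation}\label{eq:side}
\lambda(z)|e|=1+O\big(\eps_T+(1+|z|)R^{-2}\big).
\end{equation}

\section{Bounds for the covering radius}\label{sec:cov}

\subsection{Upper bound}
It suffices to cover a closed hemisphere $H$ with $n(R)/2+O(R)$ caps of radius $r_0$. Most of the centers will be the zeros of a map into the torus $\R^2/\Lambda$ that is nearly a local isometry away from a sparse set of points.

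We use Lambert's equal-area coordinates $y=(y_1,y_2)$, $|y|<2$, about the center of $H$. The area form is $R^2dy_1\wedge dy_2$, so the curvature form is $dy_1\wedge dy_2$. Write $H_a:=\{|y|\le a\}$, so that $H=H_{\sqrt2}$. By a \emph{coframe} we mean an $\R^2$-valued $1$-form that is an orientation-preserving isometry on each tangent plane. Covariant derivatives are denoted by $\nabla$.

\begin{lemma}\label{lem:frame}
On $H_{1.7}$ there are a smooth coframe $\beta$ and a $1$-Lipschitz function $s$ with $4\le s\le CR^{2/3}$ such that
\[
|\nabla^j\beta|\le Cs^{-1-j}\quad(j=1,2,3),\qquad \int_{H_{1.7}}s^{-7/4}\le CR .
\]
\end{lemma}

\begin{proof}
Choose $m$ with $8^m\le R<8^{m+1}$. For $1\le n\le m$ let $w_n:=4^n/R\le2^{-n}$. Fix a smooth function $b\ge0$ supported in $(-\frac12,\frac12)$ with integral $1$. Put $a_0(t):=t$, and for $n\ge1$ define $a_n$ by
\[
a_n(0)=0,\qquad a_n'(t)=1-\frac{2^{-n}}{w_n}\sum_{k\in\Z}b\Big(\frac{t-k2^{-n}}{w_n}\Big).
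\]
This is a smoothed sawtooth of period $2^{-n}$. On $[-2,2]$, the $j$th derivatives of $a_n$ and of $a_{n-1}$ are $O(2^{-n}w_n^{-j})$ for $0\le j\le3$. The derivative of $d_n:=a_{n-1}-a_n$ is supported within $w_n$ of $2^{-n}\Z$. Set
\[
\omega:=a_m(y_1)\,a_m'(y_2)\,dy_2+\sum_{n=1}^m\Big[a_n(y_1)\,d_n'(y_2)\,dy_2-a_{n-1}(y_2)\,d_n'(y_1)\,dy_1\Big].
\]
With $\Omega_n:=a_n'(y_1)a_n'(y_2)\,dy_1\wedge dy_2$, the exterior derivative of the first term is $\Omega_m$, and that of the $n$th bracket is $\Omega_{n-1}-\Omega_n$. Hence $d\omega=\Omega_0$ is the curvature form. Rotating a coframe changes its connection form by an arbitrary exact form, and the cap is simply connected. So there is a coframe $\beta$ whose connection form is $\omega$, up to the sign convention.

Let $W_n$ be the set of points of $H_{1.8}$ with a coordinate in $2^{-n}\Z$, and put
\[
s:=\min_{1\le n\le m}\big(4^n+\dist(\cdot,W_n)\big).
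\]
Then $4\le s\le C4^m\le CR^{2/3}$. In the metric of $S_R$, the $j$th covariant derivative of the $n$th bracket is
\[
O\big(4^{-n}(Rw_n)^{-1-j}\big)=O(4^{-n(2+j)}),
\]
and $s\le C4^n$ on its support. The first term of $\omega$ obeys the same bounds with $n=m$. Summing a geometric series gives $|\nabla^j\omega|\le Cs^{-2-j}$ for $j\le2$, and hence the bounds on $\beta$. Finally, $W_n$ consists of $O(2^n)$ smooth arcs of length $O(R)$, so
\[
\int s^{-7/4}\le C\sum_n2^nR\,(4^n)^{-3/4}=CR\sum_n2^{-n/2}\le CR.\qedhere
\]
\end{proof}

The form $\beta$ is not closed. We shall concentrate $d\beta$ into point masses with weights in $\Lambda$, without changing area to first order. The tool is the following planar lemma, proved in Section~\ref{sec:aux}. An $\R^2$-valued $1$-form on $\R^2$ is a $2\times2$ matrix field, so it has a trace. We write $\dirac_v$ for the unit mass at $v$.

\begin{lemma}\label{lem:disloc}
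Let $\sigma$ be a smooth $\R^2$-valued $2$-form supported in $\{|x|\le t\}$. Suppose that $\int\sigma\in\Lambda$ and $|D^j\sigma|\le C_0t^{-2-j}$ for $j\le2$. Then there are a set $V\ni0$ of at most three points of this disc, vectors $b_v\in\Lambda$, and a trace-free $\R^2$-valued $1$-form $\gamma$, smooth off $V$ and supported in $\{|x|\le2t\}$, such that
\[
d\gamma=\sigma-\sum_{v\in V}b_v\dirac_v,\qquad |D^j\gamma|\le C_1\dist(\cdot,V)^{-1-j}\quad(j=0,1).
\]
The constant $C_1$ depends only on $C_0$.
\end{lemma}

\begin{proof}[Proof that $\Cov(R)\le n(R)+CR$]
Write $s_p:=s(p)$. Choose a maximal family of disjoint balls $B(p,0.01s_p)$ with centers $p\in H_{1.6}$. Since $s$ is $1$-Lipschitz, the balls $B(p,0.03s_p)$ cover $H_{1.6}$. The balls $B(p,s_p/2)$ have bounded overlap, and $s$ is comparable to $s_p$ on each. Lemma~\ref{lem:frame} gives
\begin{equation}\label{eq:count}
\sum_ps_p^{1/4}\le C\int s^{-7/4}\le CR.
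\end{equation}
On $B(p,s_p/2)$ we use the normal coordinates $x$ at $p$ for which $\beta=dx$ at $p$. Because $s_p\le CR^{2/3}$, the Christoffel symbols and their first two derivatives are $O(s_p^{-2})$, $O(s_p^{-3})$ and $O(s_p^{-4})$ respectively. Thus, in these coordinates,
\begin{equation}\label{eq:frozen}
\beta=dx+O(s_p^{-1}),\qquad |D^jd\beta|\le Cs_p^{-2-j}\quad(j\le2).
\end{equation}

\emph{Step 1: dislocations.} Take smooth functions $\chi_p$ supported in $B(p,0.04s_p)$, with derivatives of order $j\le2$ bounded by $Cs_p^{-j}$, whose sum is $1$ on $H_{1.6}$. Let $\psi_p$ be a bump $2$-form at scale $s_p$, supported in $B(p,0.01s_p)$, with integral $1$. Join $p$ and $q$ if $B(p,0.03s_p)$ meets $B(q,0.03s_q)$. This graph is connected and has bounded degree. Choose a spanning tree whose root $o$ lies near $\partial H_{1.6}$.

Choose $\tau_p\in\R^2$, $|\tau_p|\le1$, congruent modulo $\Lambda$ to the sum of $\int\chi_q\,d\beta$ over $q=p$ and all descendants $q$ of $p$. Put
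\[
\sigma_p:=\chi_p\,d\beta-\tau_p\psi_p+\sum_{q\text{ child of }p}\tau_q\psi_q .
\]
Then $\int\sigma_p\in\Lambda$, and $\sigma_p$ satisfies the hypotheses of Lemma~\ref{lem:disloc} with $t=s_p/10$. Let $\gamma_p$ and $V_p$ be the resulting form and set, and let $V:=\bigcup V_p$. On $H_{1.5}$ we have $\sum\sigma_p=d\beta$, since $\psi_o$ vanishes there. So $\beta-\sum\gamma_p$ is closed on $H_{1.5}\setminus V$ and its periods lie in $\Lambda$. It is therefore the differential of a smooth map
\[
\phi_0:H_{1.5}\setminus V\to\R^2/\Lambda .
\]

Let $r:=\dist(\cdot,V)$. Every center $p$ belongs to $V$, so $r\le0.031s$ on $H_{1.5}$. It follows that if $v\in V_p$ is a nearest point of $V$ to $x\in H_{1.5}$, then $\dist(x,v)\le0.04s_p$. Write $d\phi_0=(I+E_0)\beta$. Each $\gamma_p$ is trace-free in its own coordinates, so \eqref{eq:frozen} gives
\begin{equation}\label{eq:E0}
|E_0|\le\frac Cr,\qquad|\nabla d\phi_0|\le\frac C{r^2},\qquad|\tr E_0|\le\frac{C}{rs}\le\frac C{r^2}.
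\end{equation}

\emph{Step 2: compression.} Fix a smooth nonincreasing function $h$ on $(0,\infty)$ with $h(t)=-\log t$ for $t\le\frac1{10}$ and $h(t)=0$ for $t\ge\frac15$. For $v\in V_p$ define, in the coordinates at $p$,
\[
u_{p,v}(x):=-\frac{x-v}{|x-v|^2}\,h\Big(\frac{|x-v|}{s_p}\Big).
\]
Away from $v$ its divergence lies between $0$ and $C|x-v|^{-2}$, and it equals $|x-v|^{-2}$ for $|x-v|\le s_p/10$. Where $r\ge1$, we have $|D^ju_{p,v}|\le Cr^{-1-j}\log s$ for $j=1,2$. For a constant $K\ge1$ put
\[
\phi:=\phi_0+K\sum_{p}\sum_{v\in V_p}u_{p,v},\qquad d\phi=(I+E)\beta .
\]
Let $\mathcal G_M:=\{x\in H_{1.5}:r\ge Ms^{1/8}\}$. If $M$ is large in terms of $K$, then $K\log s\le r$ on $\mathcal G_M$. By \eqref{eq:frozen} and \eqref{eq:E0}, on $\mathcal G_M$ we then have
\begin{equation}\label{eq:E}
|E|\le\frac Cr,\qquad|\nabla d\phi|\le\frac C{r^2},\qquad\frac{K/2-C}{r^2}\le\tr E\le\frac{CK}{r^2},
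\end{equation}
with $C$ independent of $K$ and $M$. The lower bound on the trace comes from the nearest point of $V$.

\emph{Step 3: covering.} For a small matrix $E$, the covering radius of $(I+E)^{-1}\Lambda$ is at most the circumradius of the image of a unit lattice triangle. This circumradius is a smooth function of $E$, and equals
\begin{equation}\label{eq:circ}
r_0\big(1-\tfrac12\tr E+O(|E|^2)\big).
\end{equation}
Indeed, its linear part is invariant under conjugation by the rotation through $2\pi/3$ and vanishes on antisymmetric matrices. It is thus a multiple of the trace, and scaling fixes the multiple.

Let $x\in H\cap\mathcal G_{2M}$. For large $M$ we have $B(x,10)\subset\mathcal G_M$. In normal coordinates $z$ at $x$ adapted to $\beta$, a lift of $\phi$ has the form
\[
\phi(x)+(I+E(x))z+O(r^{-2}),\qquad |z|\le2,
\]
and its differential is close to $I$. By \eqref{eq:circ} and \eqref{eq:E}, the affine part takes a value in $\Lambda$ at some $z$ with $|z|\le r_0\big(1-(K/4-C)r^{-2}\big)$. By the inverse function theorem, $\phi$ has a zero within $Cr^{-2}$ of that point. Fix $K$, and then $M$, large enough. Then $\phi$ has a zero within distance $r_0$ of $x$.

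Let $X'$ be the set of zeros of $\phi$ within distance $1$ of $H\cap\mathcal G_{2M}$. The remaining set $H\setminus\mathcal G_{2M}$ lies in the union of the balls $B(v,CMs_p^{1/8})$, $v\in V_p$. By \eqref{eq:count} it can be covered by $O(R)$ further caps of radius $r_0$.

\emph{Step 4: counting.} Each point of $X'$ has a neighborhood of radius less than $1$ that a lift of $\phi$ maps diffeomorphically onto the open Voronoi hexagon of $0\in\Lambda$. These neighborhoods are disjoint, and lie in $\mathcal G_M$ within distance $2$ of $H$. There $\det(I+E)\le1+CKr^{-2}$. Hence
\[
\frac{\sqrt3}2\,\#X'\le|H|+CR+CK\int_{\mathcal G_M}r^{-2}\le|H|+CR+CK\sum_p\log s_p=|H|+O(R),
\]
again by \eqref{eq:count}. Adding the two hemispheres completes the proof.
\end{proof}

\subsection{Lower bound}\label{sec:covlower}
The idea is that a covering with little waste produces a holomorphic function whose modulus is close to $\lambda^6$. This is impossible, because $\lambda$ is largest at the origin.

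\begin{proof}[Proof that $\Cov(R)\ge n(R)+cR$]
Let $X$ be an $N$-point set with covering radius at most $r_0$. We may assume $N\le2n(R)$. Work in the disc $D:=\{|z|<2R\}$ of Section~\ref{sec:stereo}, where $\frac12\le\lambda\le1$. Put $\eta_T:=\eps_T+1/R$, and let $\Sigma$ be the sum of $\eta_T^2$ over the triangles meeting $D$. Then $\Sigma\le2\sum\eps_T^2+C$, so by Lemma~\ref{lem:stab}(a) it suffices to prove $\Sigma\ge cR$.

Call $T$ \emph{regular} if $\eta_T$ is less than a small absolute constant. For regular $T$, let $z\mapsto Az+B\bar z+\mathrm{const}$ be an orientation-preserving affine map of $T$ onto a unit triangle of $\Lambda$. By \eqref{eq:side},
\[
|A|=\lambda\,(1+O(\eta_T)),\qquad B=O(\eta_T).
\]
The pair $(A,B)$ is unique up to a common sixth root of unity. So we may define
\[
f:=A^6,\qquad g:=6A^5B
\]
on regular triangles, and $f=g=0$ on the others.

Consider the form $\alpha:=f\,dz+g\,d\bar z$. If the complex number $e$ is a side of a regular triangle $T$, then $(Ae+B\bar e)^6=1$. Expanding and dividing by $e^5$ gives
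\begin{equation}\label{eq:edge}
fe+g\bar e=e^{-5}+O(\eta_T^2).
\end{equation}
The main term depends only on the edge. So the integrals of $\alpha$ along the two sides of an edge shared by $T$ and $T'$ differ by $O(\eta_T^2+\eta_{T'}^2)$. This also holds if one of the triangles is not regular, since the bound is then of order $1$. Since $\alpha$ is piecewise constant, $d\alpha$ consists of these jumps. Thus, as distributions on $D$,
\[
\bar\partial f=\partial g+\nu,\qquad|\nu|(D)\le C\Sigma,\qquad\|g\|_{L^2(D)}^2\le C\Sigma,
\]
where $\nu$ is a measure.

Extend $g$ and $\nu$ by zero outside $D$. Let $\mathcal C$ be convolution with $1/(\pi z)$, so that $\bar\partial\mathcal C$ is the identity. The Beurling transform $\partial\mathcal C$ is an isometry of $L^2$. Hence $F:=f-\partial\mathcal Cg-\mathcal C\nu$ is holomorphic in $D$, and
\[
\|F-f\|_{L^1(D)}\le CR\big(\sqrt\Sigma+\Sigma\big).
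\]
Also $\big\||f|-\lambda^6\big\|_{L^1(D)}\le C\sum\eta_T|T|\le CR\sqrt\Sigma$.

Since $|F|$ is subharmonic, its mean over $\{|z|<R\}$ is at most its mean over $D$. The mean of $\lambda^6$ over $\{|z|<R\}$ exceeds its mean over $D$ by a positive absolute constant. Therefore $cR^2\le CR(\sqrt\Sigma+\Sigma)$, and $\Sigma\ge cR$.
\end{proof}

\section{Bounds for the separation distance}\label{sec:pack}

\subsection{Lower bound}
This direction is an elementary patching argument.

\begin{proof}[Proof that $\Pack(R)\ge n(R)-CR^{4/3}$]
Let $\ell:=R^{2/3}$. The Voronoi cells of a maximal $\ell$-separated set are convex and have diameter at most $2\ell$, and there are $O(R^2/\ell^2)$ of them. On each cell, normal coordinates distort distances by a factor $1+O(\ell^2/R^2)$. In these coordinates take the lattice $(1+C\ell^2/R^2)\Lambda$, and keep its points in the cell at distance at least $1$ from the boundary. The resulting set is $1$-separated. The part of a cell within distance $2$ of its boundary has area $O(\ell)$. So the set has at least
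\[
(1-C\ell^2/R^2)\,n(R)-C\ell\cdot R^2/\ell^2\ge n(R)-CR^{4/3}
\]
points.
\end{proof}

\subsection{Upper bound}\label{sec:packupper}
The triangular lattice is described by three plane waves whose phases sum to zero. We show that in a very dense packing these waves propagate coherently over distances much larger than $R^{2/3}$. Over such distances curvature destroys the relation between their phases, by the following lemma, proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:osc}
Let $u_1,u_2,u_3\in\R^2$ be unit vectors with sum zero. Let $P$ be a real cubic polynomial with $\partial_{u_1}\partial_{u_2}\partial_{u_3}P=\mu>0$. If each $f_j$ is measurable, bounded by $1$, and constant on lines parallel to $u_j$, then
\[
\Big|\int_{|x|\le1}e^{iP}f_1f_2f_3\,dx\Big|\le C\mu^{-1/8}.
\]
\end{lemma}

\begin{proof}[Proof that $\Pack(R)\le n(R)-cR^{4/3}$]
Let $X$ be a maximal $1$-separated set. By Lemma~\ref{lem:stab}(b), it suffices to derive a contradiction from
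\[
\sum_T\eps_T\le\eta R^{4/3},
\]
where $\eta$ is a small constant. Put
\[
\ell:=LR^{2/3},\qquad w:=K\sqrt\ell .
\]
The constants will be chosen in this order: a small $\kappa$, a large $L$, a large $K$, and a small $\eta$. The constants $c$ and $C$ do not depend on them, and $o(1)$ refers to $R\to\infty$ with all four fixed. Since $R^2=\ell^3/L^3$,
\begin{equation}\label{eq:scales}
w^3\ell/R^2=o(1),\qquad w\ell^2/R^2=o(1).
\end{equation}

Use the coordinates of Section~\ref{sec:stereo}, and let $\eps$ be the function equal to $\eps_T$ on $T$. By averaging over the center $p$, we may arrange that
\begin{equation}\label{eq:mass}
\int_{|z|\le4\ell}\eps\le C(\ell/R)^2\eta R^{4/3}=C\eta L\ell .
\end{equation}
The triangles in this disc have sides bounded below and circumradii bounded above. They are therefore uniformly nondegenerate.

\emph{Step 1: a Helmholtz equation.} On each triangle, with barycentric coordinates $b_1,b_2,b_3$, define
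\[
\Psi:=\cos2\pi b_1+\cos2\pi b_2+\cos2\pi b_3 .
\]
On an edge this equals $1+2\cos2\pi b$, with $b$ the affine parameter. So $\Psi$ is continuous, bounded and uniformly Lipschitz. For the triangulation of $\Lambda$ the same formula gives
\[
\Psi_0(z)=\sum_{j=1}^3\cos(\xi_j\cdot z),\qquad|\xi_j|=k:=\frac{4\pi}{\sqrt3},\qquad\xi_1+\xi_2+\xi_3=0 .
\]
The function $\Psi_0$ is even under reflection in the sides of the lattice triangles. Hence it is a Neumann eigenfunction of a unit triangle $T_0$:
\[
\int_{T_0}\big(\nabla\Psi_0\cdot\nabla v-k^2\Psi_0v\big)=0\qquad\text{for every smooth }v.
\]
Transfer this identity to each $T$ by an affine map, use \eqref{eq:side}, and sum over $T$. We obtain
\begin{equation}\label{eq:helm}
\Big|\int\Psi\,(\Delta v+k^2\lambda^2v)\Big|\le C\int\big(\eps+\ell R^{-2}\big)\big(|v|+|\nabla v|\big)
\end{equation}
for smooth $v$ supported in $\{|z|\le3\ell\}$. On this disc
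\[
k^2\lambda^2=k^2+U+O(\ell^4/R^4),\qquad U(z):=-\frac{k^2|z|^2}{2R^2}.
\]

\emph{Step 2: transport of amplitudes.} Fix a smooth radial function $\chi$, supported in the unit disc, with $\int\chi=1$ and Fourier transform $\widehat\chi\ge0$; a convolution square will do. Let $\chi_w:=w^{-2}\chi(\cdot/w)$. For $|\xi|=k$ and $|x|\le2\ell$ define
\[
A_\xi(x):=\int\Psi(y)\,\chi_w(y-x)\,e^{-i\xi\cdot y}\,dy .
\]
Then $|A_\xi|\le C$. Insert $v(y)=\chi_w(y-x)e^{-i\xi\cdot y}$ in \eqref{eq:helm}. We have
\[
\int\Psi(\Delta+k^2)v=2i\,\xi\cdot\nabla A_\xi(x)+O(w^{-2}).
\]
By \eqref{eq:scales}, $k^2\lambda^2-k^2=U(x)+O(w^{-2})$ on $B(x,w)$. Hence
\begin{equation}\label{eq:transport}
\big|2i\,\xi\cdot\nabla A_\xi+UA_\xi\big|\le\mathcal E(x):=Cw^{-2}\Big(1+\int_{B(x,w)}\eps\Big).
\end{equation}
The function $\mathcal E$ does not depend on $\xi$, and by \eqref{eq:mass}
\begin{equation}\label{eq:tau}
\int_{|x|\le2\ell}\mathcal E\le\tau\ell,\qquad\tau:=C(K^{-2}+\eta L).
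\end{equation}
Our choices will ensure $\tau\le1$. For an angle $\theta$ and $j=1,2,3$, put
\[
u_j^\theta:=e^{i(\theta+2\pi j/3)},\qquad A_j^\theta:=A_{ku_j^\theta}.
\]

\emph{Step 3: local structure.} Let $D:=\{|x|\le\ell\}$. Call $x\in D$ \emph{good} if $\int_{B(x,2w)}\eps\le\kappa$. By \eqref{eq:mass}, the other points of $D$ have area at most
\begin{equation}\label{eq:bad}
CK^2\eta L\kappa^{-1}\ell^2 ,
\end{equation}
which we shall make less than $\kappa\ell^2$.

Let $x$ be good. All triangles near $B(x,w)$ are then nearly equilateral, so six meet at each vertex. As the disc is simply connected, their affine maps onto unit triangles of $\Lambda$ can be chosen to form a continuous orientation-preserving map $\phi$ on $B(x,w)$. It satisfies $\Psi=\Psi_0\circ\phi$.

By \eqref{eq:side}, on $T$ the matrix $D\phi$ is within $C\eps_T'$ of $\lambda(x)SO(2)$, where $\eps_T':=\eps_T+w\ell/R^2$. Its values on adjacent triangles $T,T'$ agree on their common edge, so they differ by $O(\eps_T'+\eps_{T'}')$. By \eqref{eq:scales}, the total variation of $D\phi$ on $B(x,w)$ is therefore at most $C\kappa+o(1)$. By the Poincar\'e inequality for functions of bounded variation, $D\phi$ is within $(C\kappa+o(1))/w$ in mean of a constant matrix. Since $1-\lambda(x)=o(1/w)$, this matrix may be taken to be a rotation. A second application of the inequality shows that $\phi$ is within $C\kappa+o(1)$ in mean of a rigid motion. Thus there are an angle $\theta_x$ and a point $y_x$ with
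\[
w^{-2}\int_{B(x,w)}\Big|\Psi(y)-\sum_{j=1}^3\cos\big(ku_j^{\theta_x}\cdot(y-y_x)\big)\Big|\,dy\le C\kappa+o(1).
\]

The angle $\theta_x$ matters only modulo $\pi/3$. Given $\theta$, take the representative nearest to $\theta$. Of the six exponentials in the sum, only one then contributes more than $o(1)$ to $A_j^\theta(x)$. So
\[
A_j^\theta(x)=\tfrac12\,a\,e^{i\varphi_j}+O(\kappa)+o(1),
\]
where
\[
a:=\widehat\chi\big(wk(e^{i\theta}-e^{i\theta_x})\big)\ge0,\qquad
\varphi_j:=k(u_j^{\theta_x}-u_j^\theta)\cdot x-ku_j^{\theta_x}\cdot y_x .
\]
The three phases $\varphi_j$ sum to zero. Consequently,
\begin{equation}\label{eq:triple}
A_1^\theta A_2^\theta A_3^\theta(x)=\tfrac18a^3+O(\kappa)+o(1)\qquad\text{for all good $x$ and all $\theta$.}
\end{equation}

Let $\Theta$ be an equally spaced subset of $[0,\pi/3)$ with spacing $c_0/w$, where $c_0$ is a small constant. Then for each good $x$ some $\theta\in\Theta$ gives $a\ge\frac34$. For small $\kappa$, the sets
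\[
G_\theta:=\big\{x\text{ good}:\ |A_j^\theta(x)|\ge\tfrac13\text{ for }j=1,2,3\big\},\qquad\theta\in\Theta,
\]
therefore cover the good points, and $\sum_\theta|G_\theta|\ge\ell^2$.

\emph{Step 4: one orientation occupies a fixed fraction of $D$.} For fixed $j$, the frequencies $ku_j^\theta$, $\theta\in\Theta$, are $c/w$-separated. The function $\Psi\chi_w(\cdot-x)$ is supported in a disc of radius $w$. The Plancherel--P\'olya inequality gives
\[
\sum_{\theta\in\Theta}|A_j^\theta(x)|^2\le Cw^2\|\Psi\chi_w(\cdot-x)\|_2^2\le C .
\]
So, for each $j$, the sets $Z_j^\theta:=\{|x|\le2\ell:|A_j^\theta(x)|>\frac14\}$ have bounded overlap. Put
\[
g_j^\theta:=\big(|A_j^\theta|-\tfrac14\big)_+,\qquad m_j^\theta:=\int_{Z_j^\theta}\big(\mathcal E+\ell^{-1}\big).
\]
By \eqref{eq:tau}, $\sum_\theta m_j^\theta\le C\ell$.

Since $U$ is real, \eqref{eq:transport} bounds the derivative of $g_j^\theta$ in the direction $u_j^\theta$ by $C\mathcal E$ on $Z_j^\theta$. Off $Z_j^\theta$ it vanishes almost everywhere. A line that meets $D$ cuts $\{|x|\le2\ell\}$ in a chord longer than $\ell$. If the line is parallel to $u_j^\theta$, the maximum of $g_j^\theta$ on that chord is thus at most $C\int(\mathcal E+\ell^{-1})\mathbf 1_{Z_j^\theta}$, taken along the chord. These maxima have integral at most $Cm_j^\theta$ over the family of such lines. The directions $u_1^\theta$ and $u_2^\theta$ are transversal, so, as in the Loomis--Whitney inequality,
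\[
|G_\theta|\le144\int_Dg_1^\theta g_2^\theta\le Cm_1^\theta m_2^\theta .
\]
It follows that $\sum_\theta|G_\theta|^{1/2}\le C\ell$. Together with $\sum_\theta|G_\theta|\ge\ell^2$, this shows that $|G_\theta|\ge c\ell^2$ for some $\theta$, with $c$ independent of $\kappa$.

Fix this $\theta$ and drop it from the notation. By \eqref{eq:triple}, the real part of $A_1A_2A_3$ is at least $\frac1{27}-C\kappa-o(1)$ on $G_\theta$, and at least $-C\kappa-o(1)$ at every good point. The other points of $D$ have area less than $\kappa\ell^2$. Fixing $\kappa$ small enough, we get
\begin{equation}\label{eq:big}
\operatorname{Re}\int_DA_1A_2A_3\ge c_1\ell^2
\end{equation}
with an absolute constant $c_1>0$.

\emph{Step 5: the effect of curvature.} Write $x=t_ju_j+y_ju_j^\perp$, and define
\[
\Phi_j(x):=\frac1{2k}\int_0^{t_j}U(tu_j+y_ju_j^\perp)\,dt .
\]
By \eqref{eq:transport}, $|\partial_{u_j}(e^{-i\Phi_j}A_j)|\le C\mathcal E$. Let $f_j(x):=A_j(y_ju_j^\perp)$, a bounded function that is constant on lines parallel to $u_j$. Integrating along these lines and using \eqref{eq:tau} gives
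\[
\|A_j-e^{i\Phi_j}f_j\|_{L^1(D)}\le C\tau\ell^2 .
\]
The sum $\Phi:=\Phi_1+\Phi_2+\Phi_3$ is a cubic polynomial, and
\[
\partial_{u_1}\partial_{u_2}\partial_{u_3}\Phi=\frac1{2k}\sum_{i<j}\partial_{u_i}\partial_{u_j}U=-\frac{k}{2R^2}\sum_{i<j}u_i\cdot u_j=\frac{3k}{4R^2}.
\]
Apply Lemma~\ref{lem:osc} to $P(x)=\Phi(\ell x)$, for which $\mu=\frac34kL^3$. This yields
\[
\Big|\int_DA_1A_2A_3\Big|\le C\big(L^{-3/8}+\tau\big)\ell^2 .
\]
Now choose $L$ with $CL^{-3/8}<c_1/3$. Then choose $K$ large and $\eta$ small, so that $\tau\le1$, $C\tau<c_1/3$, and \eqref{eq:bad} is less than $\kappa\ell^2$. For large $R$ this contradicts \eqref{eq:big}.
\end{proof}

Together with Section~\ref{sec:cov}, this proves Proposition~\ref{prop:main}.

\section{Proofs of Lemmas~\ref{lem:stab}, \ref{lem:disloc} and \ref{lem:osc}}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
The plane of a Delaunay triangle is at distance $R-O(1/R)$ from the center of $S_R$. So central projection changes areas by a factor $1+O(R^{-2})$, and $\sum|T|=4\pi R^2+O(1)$. As there are $2N-4$ triangles,
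\begin{equation}\label{eq:area}
\sum_T\Big(|T|-\frac{\sqrt3}4\Big)=\frac{\sqrt3}2\big(n(R)-N\big)+O(1).
\end{equation}

(a) A triangle with circumradius $r$ and angles $\vartheta_i$ has sides $2r\sin\vartheta_i$ and area $2r^2\prod\sin\vartheta_i$. The product has a unique, nondegenerate maximum at the equilateral triangle. For $r\le r_0$ it follows that
\[
\frac{\sqrt3}4-|T|\ge c\Big[(r_0-r)+\sum_i(\vartheta_i-\pi/3)^2\Big]\ge c\,\eps_T^2 .
\]
Now use \eqref{eq:area}.

(b) By maximality, the circumradii are at most $1$. The sides are at least $1-O(R^{-2})$, so by the sine rule all angles are at least $\pi/6-O(R^{-2})$. The largest angle $\vartheta$ thus lies in $[\pi/3,\,2\pi/3+O(R^{-2})]$. If $l_1,l_2$ are the sides adjacent to it, then $|T|=\frac12l_1l_2\sin\vartheta$. Hence
\begin{equation}\label{eq:lin}
|T|-\frac{\sqrt3}4\ge c\min(\eps_T,\widetilde\eps_T)-CR^{-2},
\end{equation}
where $\widetilde\eps_T$ is the maximal deviation of the ordered side lengths from $(1,1,\sqrt3)$.

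Call $T$ \emph{exceptional} if $\widetilde\eps_T$ is less than a small absolute constant. Let $T'$ be the neighbor of an exceptional triangle $T$ across its long side. Then $\eps_{T'}\ge\frac12$. If $T'$ were exceptional too, the two triangles would nearly form a rhombus with diagonals $\sqrt3$ and $1$. The third vertex of $T'$ would then lie near the center of the empty cap of $T$, which is impossible. So $T'$ is not exceptional. Each triangle plays the role of $T'$ at most three times. Therefore
\[
\sum_T\eps_T\le C\sum_{T\text{ not exceptional}}\eps_T\le C\sum_T\min(\eps_T,\widetilde\eps_T).
\]
There are $O(R^2)$ triangles, so the claim follows from \eqref{eq:lin} and \eqref{eq:area}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:disloc}]
By scaling we may take $t=1$. Here constants depend on $C_0$. Let $J$ be the rotation through $\pi/2$. For $b\in\R^2$ consider the multivalued function
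\[
h_b(x):=\frac{\arg x}{2\pi}\,(J^{-1}b)\cdot x .
\]
The vector field $J\nabla h_b$ is divergence-free and increases by $b$ around the origin. So its differential $\Gamma_b:=D(J\nabla h_b)$ is single-valued and trace-free. It is homogeneous of degree $-1$, depends linearly on $b$, and satisfies $d\Gamma_b=b\,\dirac_0$.

Let $b_0:=\int\sigma$ and $m:=\int(J^{-1}\sigma(y))\cdot y$; both are bounded. Let $e:=1\in\Lambda$, choose a bounded integer $n\ge\max(1,|m|)$, and put $v:=(m/2n)J^{-1}e$. Then $|v|\le\frac12$, and the vector measure
\[
\nu:=\sigma-b_0\dirac_0-ne\,\dirac_v+ne\,\dirac_{-v}
\]
satisfies
\begin{equation}\label{eq:moments}
\int d\nu=0,\qquad\int\big(J^{-1}d\nu(y)\big)\cdot y=0 .
\end{equation}
Take $V:=\{0,v,-v\}$ and $\gamma_0(x):=\int\Gamma_{d\nu(y)}(x-y)$. This form is trace-free and $d\gamma_0=\nu$. On $\{|x|\le2\}$ it obeys the required bounds, since the contribution of $\sigma$ is bounded in $C^1$.

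For $|x|>1$ we have $\gamma_0=D(J\nabla h)$, where $h(x):=\int h_{d\nu(y)}(x-y)$. One circuit around the unit disc adds $\int(J^{-1}d\nu(y))\cdot(x-y)$ to $h$, and this vanishes by \eqref{eq:moments}. So $h$ is single-valued, with bounded derivatives on $\{1.2\le|x|\le2\}$. Let $\zeta$ be smooth, equal to $0$ for $|x|\le1.2$ and to $1$ for $|x|\ge1.8$. Then $\gamma:=\gamma_0-D(J\nabla(\zeta h))$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:osc}]
Let $\Omega$ be a convex subset of the unit disc, and let $f$ be bounded by $1$ and constant on lines parallel to a unit vector $u$. For bounded $F$, the Cauchy--Schwarz inequality over these lines gives
\[
\Big|\int_\Omega fF\Big|^2\le2\int_{-2}^2\Big|\int_{\Omega\cap(\Omega-hu)}F(x+hu)\overline{F(x)}\,dx\Big|\,dh .
\]
Apply this with $u=u_1$ to remove $f_1$, and then with $u=u_2$ to remove the translates of $f_2$. The integral $I$ of the lemma then satisfies
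\[
|I|^4\le C\int_{-2}^2\int_{-2}^2\Big|\int_{\Omega_{h_1,h_2}}e^{iQ}\,\widetilde f\,dx\Big|\,dh_1\,dh_2 .
\]
Here $\Omega_{h_1,h_2}$ is convex, $\widetilde f$ is a product of translates of $f_3$ and $\overline{f_3}$, and $Q$ is the second difference of $P$ with steps $h_1u_1$ and $h_2u_2$. The function $Q$ is affine, with $\partial_{u_3}Q=\mu h_1h_2$. Integrating first along $u_3$, we bound the inner integral by
\[
C\min\big(1,|\mu h_1h_2|^{-1}\big)\le C|\mu h_1h_2|^{-1/2}.
\]
Hence $|I|^4\le C\mu^{-1/2}$.
\end{proof}

\end{document}
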